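\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\LPF}{\mathbf{LPF}}

\title{Optimal Time and Space Construction of the LZ77 Factorization for Integer Alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The LZ77 factorization underlies many compressors and compressed indexes, and computing it is a major application of suffix arrays.
We consider a read-only string of length $N$ over an integer alphabet $[1,N^{O(1)}]$ whose factorization has $z$ phrases.
We give a deterministic word RAM algorithm that computes the exact factorization in $O(N)$ time and $O(z)$ words, for every $z$.
Thus the time is linear in the input and the space is linear in the output.
Earlier linear time algorithms use about $N\log\sigma$ bits or more for $\sigma$ distinct characters, however small $z$ is.
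Within $O(z)$ words, [Fischer et al., ESA 2015] obtain an approximation in randomized $O(N\log N)$ time.
We also determine the complexity below $z$ words up to polylogarithmic factors.
With $s\le z$ words and a write-only output, the time is $\widetilde\Theta(Nz/s)$, where the upper bound is randomized.
\end{abstract}

\section{Introduction}
The LZ77 factorization~\cite{LZ76,ZL77} splits a string greedily into phrases, each of which is a new character or the longest substring that also starts at an earlier position.
Its size $z$ can be far smaller than the length $N$ of the string.
Once it is known, compressed indexes can be built in $z\log^{O(1)}N$ time~\cite{KK20,KK23}, so computing the factorization dominates their construction in both time and space~\cite{KK24,EN26}.

The classical linear time method derives the factorization from the suffix array and LCP array~\cite{CI08}.
Goto~\cite{Goto} showed how to build both arrays in linear time with $O(1)$ extra words, and Li et al.~\cite{LLH} independently did so for the suffix array.
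The remaining cost of this method is the size of the arrays themselves, which is $\Theta(N)$ words.

In this paper, we compute the exact factorization deterministically in $O(N)$ time and $O(z)$ words (Theorem~\ref{thm:main}).
The value of $z$ is not known in advance.
We work in the word RAM with $\Theta(\log N)$-bit words.
The input is read-only, has one character from $[1,N^{O(1)}]$ per word, and is not counted in the space.
Both bounds are optimal up to constant factors, since the input has to be read and the output occupies $\Theta(z)$ words.

\textbf{Factorization in linear time.}
Goto and Bannai~\cite{GB14} reduced the space to $N+O(\sigma)$ words for an alphabet of size $\sigma$.
Later, $O(N\log\sigma)$ bits were reached with randomization~\cite{BP16} and then deterministically~\cite{KS16,MNN17}.
In that space, a string with several characters packed in each word can even be factorized in sublinear time~\cite{Ellert23,KK24}.
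We do not consider packed input.
Since $z=O(N/\log_\sigma N)$, our space bound is never asymptotically larger than these, and it is far smaller for repetitive strings.

\textbf{Factorization in compressed space.}
Policriti and Prezza~\cite{PP18} use $O(N\log r)$ time and $O(r)$ words, where $r$ is the number of runs in the Burrows--Wheeler transform.
Nishimoto et al.~\cite{NIIBT20} use $O(z\log N\log^*N)$ words and superlinear time.
G\k{a}sieniec et al.~\cite{GKPR96} use $O(z)$ words and time polynomial in $z$ per character.
Fischer et al.~\cite{FGGK15} compute a parse with $(1+\varepsilon)z$ phrases in randomized $O(\varepsilon^{-1}N\log N)$ time and $O(z)$ words.
To our knowledge, linear time in $O(z)$ words was not known even for a randomized constant-factor approximation.

Our algorithm treats the phrase lengths in $[L,2L)$ separately for each power of two $L$, called a \emph{scale}.
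One scale needs an index of $\Theta(z)$ words.
The greedy parse switches between scales unpredictably, and we can afford neither to keep all the indexes nor to rebuild them repeatedly from the string.
We resolve this in three steps.
\begin{enumerate}
\item Given any parse with $m$ phrases of average length about $\tau$, we build the index of a scale from the parse alone, in $O(m)$ words and $O(m\log^{O(1)}\tau)$ time. The overhead depends on $\tau$ and not on $N$.
\item With these indexes, we maintain a parse with $O(z)$ phrases at constant amortized cost per character.
\item We turn this parse into the exact one. For large $\tau$, we bound the number of positions that have to be examined. For small $\tau$, each scale keeps a buffer with $O(1)$ bits per position, and the buffer sizes make both the space and the refilling time geometric sums.
\end{enumerate}
We build on recompression~\cite{Jez15,KRRW24}, block trees~\cite{blocktree}, and the small-space constructions of Kosolobov and Sivukhin~\cite{KoSi24}.
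Other borrowed ideas are credited where they are used.

\textbf{Time--space trade-offs.}
If the phrases are sent to a write-only output, fewer than $z$ words may suffice.
K\"arkk\"ainen et al.~\cite{KKP13} use $O(s)$ words and $O(N^2/s)$ time for small alphabets.
We show that the right bound for $s\le z$ is $Nz/s$, up to polylogarithmic factors (Theorem~\ref{thm:tradeoff}).
In particular, linear time requires $\Omega(z)$ bits even when the output is not stored.

\textbf{Organization.}
Section~\ref{sec:prelim} fixes the notation.
Section~\ref{sec:framework} explains recompression and carries it out on a parse.
Section~\ref{sec:index} gives the index for one scale.
Sections~\ref{sec:approx} and~\ref{sec:exact} construct an approximate parse and the exact factorization, respectively.
Section~\ref{sec:tradeoff} proves the trade-off.
Two routines are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}
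Let $T=T[0..N)$ be the input, where $N$ exceeds a suitable constant.
A \emph{fragment} $T[i..j)$ is a substring specified by its position.
A \emph{parse} partitions $T$ into \emph{phrases}.
A phrase is either a \emph{literal}, which is one explicitly stored character, or a \emph{copy}, which is stored as its length and a \emph{source}.
A source is a smaller position at which the same string occurs, and the two occurrences may overlap.

For a parse, $\Gamma$ denotes the set consisting of $N$ and the starting positions of the phrases.
A fragment $T[i..j)$ \emph{touches} $\Gamma$ if $[i,j]\cap\Gamma\ne\emptyset$.
A nonempty fragment that is not contained in a copy touches $\Gamma$.
In particular, \emph{the leftmost occurrence of every nonempty substring touches $\Gamma$.}

Let $\LPF[i]$ be the largest $d$ such that $T[i..i+d)$ also occurs at a position smaller than $i$, with $\LPF[0]=0$.
We have $\LPF[i+1]\ge\LPF[i]-1$, so $f(i)=i+\LPF[i]$ is non-decreasing.
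In the \emph{LZ77 factorization}, the phrase starting at $i$ is a literal if $\LPF[i]=0$ and a copy of length $\LPF[i]$ otherwise.
Its size $z$ is minimum among all parses~\cite{LZ76}.
Truncating it gives the factorization of a prefix.

A \emph{trie} is a compacted trie with one leaf per string, as if each string had its own end marker.
It stores string depths, and the order of children is arbitrary.
After linear preprocessing, it gives the length of the longest common prefix of any two of its strings in $O(1)$ time~\cite{HT84}.

\begin{theorem}[\cite{KoSi24}]\label{thm:ks}
Let $U$ be a read-only string of length $n$ over $[0,n^{O(1)}]$, and let $b=\Omega(\log^2 n)$.
Each of the following can be computed deterministically in $O(n\log_b n)$ time and $O(b)$ words of $\Theta(\log n)$ bits.
\begin{enumerate}
\item The trie of any $b$ given suffixes of $U$.
\item For $\lambda=n/b\ge4$, a set $P$ of $O(b)$ positions with two properties.
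\begin{enumerate}
\item If $U[i-\lambda..i+\lambda]=U[j-\lambda..j+\lambda]$, then $i\in P$ if and only if $j\in P$.
\item If $i<j$ are consecutive in $P\cup\{0,n-1\}$ and $j-i>\lambda$, then $U[i..j]$ has a period of at most $\lambda/4$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\section{Recompression Framework}\label{sec:framework}
In this section and the next, $T$ is given by a parse with $O(m)$ phrases.
Its length is $N=O(m\tau)$ for a power of two $\tau\ge2$, and its characters are at most $(m\tau)^{O(1)}$.
We cut the phrases at all multiples of $\tau$, so that these belong to $\Gamma$ and still $|\Gamma|=O(m)$.

We call a computation \emph{fast} if it is deterministic, reads only the parse, and uses $O(m\log^{O(1)}\tau)$ time and $O(m)$ words.
For example, radix sorting $O(m)$ integers bounded by $(m\tau)^{O(1)}$ in base $m+1$ is fast.
The next lemma is a form of the winding technique of Farach and Thorup~\cite{FT98}; see also~\cite{BEGGP20}.
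It is proved in Appendix~\ref{app:trace}.

\begin{lemma}\label{lem:trace}
Given $O(m)$ nonempty fragments of equal length, a fast computation finds for each an occurrence that is not contained in a copy.
\end{lemma}

\subsection{Restricted Recompression}
We use a variant of restricted recompression~\cite{Jez15,KRRW24}, which produces coarser and coarser partitions of $T$ into \emph{blocks}.
Every block has a label called its \emph{root}.
A root stands for a string, and the block is a power of that string.
The \emph{type} of a block is its root together with its length.

At level $0$, every character is a block and is its own root.
Level $h\ge1$ is obtained from level $h-1$ by 16 rounds, in which a block is \emph{short} if its length is at most $2^h$.
A round has two steps.

\textbf{Run step:}
Merge every maximal sequence of two or more short blocks of the same type.
The new root is identified by this step and that type, and it stands for one of the merged blocks.

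\textbf{Pair step:}
Classify the types as left or right.
Merge every short left block with the next block if the latter is short and right.
The new root is identified by this step and the two types, and it stands for the whole new block.

After a run step, adjacent short blocks have different types.
A level-$h$ block longer than $2^{h+1}$ was made by a run step, and its root has length at most $2^h$.

A position $x\in[0,N]$ is a \emph{boundary} if a block starts or ends there.
The \emph{record} of $x$ says whether $x$ is a boundary and, if so, gives the roots of the adjacent blocks.
The record of $x$ after a step depends only on the previous records within distance $2^{h+1}$ of $x$, because at most two short blocks on each side matter.
Let $\alpha_h=128\cdot2^h$.
Since $\alpha_{h-1}+32\cdot2^{h+1}=\alpha_h$, induction gives the following.

\begin{lemma}\label{lem:local}
If $T[x-\alpha_h..x+\alpha_h)=T[y-\alpha_h..y+\alpha_h)$, then $x$ and $y$ have equal records initially and after every step up to level $h$.
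\end{lemma}

\subsection{Compute a Level near Phrase Ends}
The level-$h$ \emph{cells} are the intervals $[k\alpha_h,(k+1)\alpha_h)$, restricted to $[0,N]$.
A cell is \emph{marked} if it has a position within distance $16\alpha_h$ of $\Gamma$.
Every level has $O(m)$ marked cells.

We want the marked cells of every level to contain $O(m)$ boundaries.
A cell with many boundaries is harmful if its content reappears in many marked cells of higher levels, so we give weights to the cells.
Weighted choices of the classification also appear in~\cite{KK23}.
Our weights come from block tree pointers~\cite{blocktree}, which allows us to compute them one level at a time.

\begin{lemma}\label{lem:level}
Let $\alpha_H=O(\tau)$.
For a suitable choice of the classifications, the marked level-$H$ cells contain $O(m)$ boundaries, and a fast computation lists them with their records.
Each root is given by an integer name and its length.
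\end{lemma}
\begin{proof}
\emph{References.}
The \emph{window} of a marked level-$h$ cell $D$ consists of $D$ and its two neighbors.
It is the union of at most six cells $C$ of level $h-1$.
If $C$ is marked, we say that $D$ \emph{refers} to $C$.
Otherwise, we extend $C$ by $\alpha_{h-1}$ on both sides, which stays inside $T$, and apply Lemma~\ref{lem:trace}.
The resulting occurrence touches $\Gamma$, so the image of $C$ lies in at most two marked cells, and $D$ refers to these.
By Lemma~\ref{lem:local}, $C$ and its image have the same records at level $h-1$.
Each $D$ makes at most 12 references.

\emph{Weights.}
Marked cells of level $H$ have weight $1$.
For lower levels, let
\[
 w(C)=1+\Bigl\lfloor\frac1{24}\sum_{D\text{ refers to }C}w(D)\Bigr\rfloor ,
\]
counting references with multiplicity.
The total weight of a level is at most $O(m)$ plus half that of the level above, so it is $O(m)$.
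Whenever we need the weights or references of a level, we recompute them downward from level $H$.
In total, this takes $O(H^2)$ calls to Lemma~\ref{lem:trace} and $O(m)$ words.

\emph{Simulation.}
Let $\Phi_h$ be the sum, over the marked level-$h$ cells $D$, of $w(D)$ times the number of level-$h$ boundaries in $D$.
Then $\Phi_0=O(m)$.
The records of level $0$ are obtained from Lemma~\ref{lem:trace} with length $1$, which leads to literals.

For $h\ge1$, we give every marked $D$ a private copy of its window, filled with records from the cells it refers to.
Even when weighted by $w(D)$, these copies contain at most $24\Phi_{h-1}$ boundaries.
We perform the 32 steps on all windows simultaneously and name the new roots by sorting.
Each step invalidates at most $2^{h+1}$ positions at each end of a window, and we discard them.
The records within distance $\alpha_h/2$ of $D$ therefore remain correct.

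Before a pair step, we form a directed graph on the types.
For each marked $D$ and each boundary in $D$ between two short blocks, it has an arc of weight $w(D)$ from the first type to the second.
There are no loops.
Place the vertices greedily to cut at least half of the weight, and take the better of the two orientations.
Then at least a quarter of the weight goes from left to right, and these boundaries disappear.
Types outside the graph are classified as left.

Only $O(1)$ boundaries of $D$ give no arc, because $|D|\le128\cdot2^h$.
Hence a round reduces the weighted number $\Psi$ of boundaries in marked cells to at most $\frac34\Psi+O(m)$.
It follows that
\[
 \Phi_h\le24\,(3/4)^{16}\,\Phi_{h-1}+O(m)\le\Phi_{h-1}/4+O(m).
\]
Thus $\Phi_h=O(m)$ for all $h$, and each of the $O(\log\tau)$ levels is processed by a fast computation.
\end{proof}

\subsection{Build Tries of Fragments}
\begin{lemma}\label{lem:trie}
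A fast computation builds the trie of any $O(m)$ fragments of length $O(\tau)$, or the trie of their reversals.
\end{lemma}
\begin{proof}
We first show how to \emph{name} $O(m)$ fragments of a common length $d=O(\tau)$, so that two names are equal exactly when the strings are.
Take the least $H$ with $\alpha=\alpha_H\ge d$, and a new character $\#$.
For each fragment $F$, append $\#^{2\alpha}F\#^{2\alpha}$ to $T$, using $O(1)$ phrases.
Apply Lemma~\ref{lem:level} to the extended string.
If the appended $F$ starts at $u$, list the boundaries in $[u-\alpha,u+d+\alpha]$ with their offsets from $u$ and their records.
These lists have total length $O(m)$.

By Lemma~\ref{lem:local}, $F$ determines its list.
Conversely, every block overlapping $F$ has an end in the listed range.
Otherwise it would have a period of at most $2^H$ and contain $\#^\alpha$, so it would consist of $\#$ only.
An end and the root of a block determine its characters, so the list determines $F$.
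Radix sorting the lists gives the names.

We now refine the trie from coarse to fine, as in~\cite{IKK14}.
For decreasing $k$, we keep the tree in which the lowest common ancestor of two leaves has as its depth their common prefix length, rounded down to a multiple of $2^k$.
Initially it is a star.
To pass from $k$ to $k-1$, consider each node $v$, of depth $\ell$.
For each child of $v$, pick a leaf below it and name the $2^{k-1}$ characters following the first $\ell$.
A string that is too short gets a unique name.
Two or more children with the same name receive a new parent of depth $\ell+2^{k-1}$, and unary nodes other than the root are removed.
This takes $O(\log\tau)$ naming calls.
Reversals are handled symmetrically.
\end{proof}

\section{Index for One Scale}\label{sec:index}
Fix a power of two $L\le\tau$.
A position is \emph{near} if it is within distance $2L$ of $\Gamma$.
There are $O(mL)$ near positions, and every other position $i$ has $\LPF[i]\ge2L$.
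For $L=\tau$, all positions are near.

We select $O(m)$ positions, called \emph{anchors}, and reduce the computation of $\LPF[i]$ to at most two queries on anchors.
The use of consistently chosen anchors, with special ones for periodic regions, follows~\cite{KK19,CKPR21}.

\subsection{Anchors}
If $L<512$, all near positions are anchors, and we set $a(i)=i$.
Otherwise, let $\alpha=L/4$, and apply Lemma~\ref{lem:level} with $\alpha_H=\alpha$.

Consider a block $[x,y)$ longer than $2\alpha$, with root length $p\le\alpha/128$.
Let $[q,e)\supseteq[x,y)$ be the maximal interval on which $T$ has period $p$.
Then
\begin{equation}\label{eq:run}
 x-q<\alpha\quad\text{and}\quad e-y<\alpha .
\end{equation}
Indeed, if $q\le x-\alpha$, then Lemma~\ref{lem:local} makes $x+p$ a boundary, which is impossible.
The other inequality is symmetric.
Let $\varphi$ be the least position that is at least $q$ and congruent to $x$ modulo $p$.

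The anchors are the boundaries in marked cells, together with $\varphi$ and $\varphi+p$ for every block whose start is in a marked cell, and $e$ for every block whose end is in a marked cell.
We obtain $p$ from the record, and we compute $q$ and $e$ by Lemma~\ref{lem:trie}, extending the period by at most $\alpha$ characters.
By~\eqref{eq:run}, this is exact for blocks longer than $2\alpha$.
For other blocks it only adds $O(m)$ harmless anchors.

For a near position $i$ with $i+L\le N$, we define up to two anchors $a(i)$ and $e(i)$ from the interval $Z(i)=[i+\alpha,i+3\alpha]$.

\textbf{Case A: $Z(i)$ contains a boundary.}
Then $a(i)$ is the first such boundary, and $e(i)$ is undefined.

\textbf{Case B: $Z(i)$ lies strictly inside a block $[x,y)$.}
Let $p,q,e,\varphi$ be as above.
An end of the block is \emph{visible} if it lies in the same maximal sequence of consecutive marked cells as $i$.
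All positions within distance $2L$ of $i$ are in marked cells.
So $i\ge q+p$ if $x$ is invisible, and $e>i+2L$ if $y$ is invisible.
For $L=\tau$, both ends are visible.
\begin{itemize}
\item If $y$ is visible, let $e(i)=e$.
\item If $i<q+p$, let $a(i)$ be the least position that is at least $\max(i,q)$ and congruent to $x$ modulo $p$. It equals $\varphi$ or $\varphi+p$.
\end{itemize}

Whenever $a(i)$ is defined, $0\le a(i)-i<L$.
Within an interval of near positions, these data change only when an end of $Z(i)$ passes a boundary, or when $i$ passes some $\varphi$, some $q+p$, or $N-L$.
Hence the near positions split into $O(m)$ \emph{groups}, which are intervals on which the data are constant.
One scan finds the groups.

\subsection{Queries}
Each anchor $a$ has a \emph{right string}, which is a prefix of $T[a..N)$, and a \emph{left string}, which is the reversal of $T[a-\rho(a)..a)$ for a length $\rho(a)$.
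An \emph{index} consists of the anchors, the groups, and the tries of the left and of the right strings.
We use two versions, each with a \emph{cap} $\Lambda$.
All strings are clipped at the ends of $T$.
\begin{itemize}
\item In the \emph{local index}, left and right strings have length $2L$, and $\Lambda=2L$. By Lemmas~\ref{lem:level} and~\ref{lem:trie}, a fast computation builds it.
\item The \emph{full index} is defined only for $L=\tau$. Right strings are whole suffixes. Left strings have length $2L$, increased to $2L+y-x$ for the anchor $e$ of a block $[x,y)$ longer than $2\alpha$. Any cap $\Lambda\in[L,\infty]$ is allowed, and it may depend on $i$.
\end{itemize}
In both versions, $\sum_a(\rho(a)+1)=O(mL)$.

For $0\le t\le\rho(a)$, consider the anchors $a'<a$ whose left strings share at least $t$ initial characters with that of $a$.
Let $Q(a,t)$ be $t$ plus the maximum common prefix length of the right strings of $a$ and such an $a'$, or $0$ if there is no such $a'$.
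Clearly $Q(a,t)\le\LPF[a-t]$, and a maximizing $a'$ gives the source $a'-t$.

The \emph{estimate} for a near position $i$ is $0$ if $i+L>N$.
Otherwise it is given by the first applicable rule.
\begin{enumerate}
\item If $e=e(i)$ is defined, $e-i<\Lambda$, and $Q(e,e-i)>e-i$, it is $Q(e,e-i)$.
\item If $a=a(i)$ is defined, it is $Q(a,a-i)$.
\item It is $\min(\Lambda,e-i)$, which equals $\Lambda$ if $y$ is invisible.
\end{enumerate}
The query in Rule 1 is legal in the full index, since $e-i<y-x+2\alpha$ by~\eqref{eq:run}.

\begin{lemma}\label{lem:estimate}
The estimate for $i$ is at most $\LPF[i]$.
If $\LPF[i]\ge L$, it is at least $\min(\Lambda,\LPF[i])$.
If $L\le\LPF[i]<\Lambda$, it is therefore exact, and it comes with a source.
\end{lemma}
\begin{proof}
Rule 3 is reached only in Case B with $i\ge q+p$, where $T[i..e)$ also occurs at $i-p$.
This proves the upper bound.
If Rule 3 gives a value below $\Lambda$, then $y$ is visible, so $p$ and the source $i-p$ are known.

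Let $d=\min(\Lambda,\LPF[i])\ge L$, and let $j<i$ be the leftmost occurrence of $T[i..i+d)$.
It touches $\Gamma$, and either $d\le2L$ or $L=\tau$, so $j$ is near.
If $L<512$, then $j$ is an anchor and $Q(i,0)\ge d$.
Otherwise, by Lemma~\ref{lem:local}, $Z(i)$ and $Z(j)$ have the same records after every step.
In Case A, this gives $a(j)-j=a(i)-i$, and Rule 2 yields at least $d$.

In Case B, $j$ is also in Case B, with parameters $x',y',p',q',e'$.
The last boundaries in $Z(i)$ and in $Z(j)$ disappear in the same step.
This is a run step, and the two blocks it creates are never merged again.
Just before it, the boundaries in $Z(i)$ form a progression with difference $p$ and at least two terms, and likewise for $Z(j)$ and $p'$.
Hence $p'=p$ and $x'-j\equiv x-i\pmod p$.

Suppose that $i+d>e$.
The mismatch $T[e]\ne T[e-p]$ lies inside $T[i..i+d)$, so $e'-j=e-i<d\le\Lambda$.
Both $y$ and $y'$ are then visible.
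The anchor $e'$ shows that $Q(e,e-i)\ge d>e-i$, so Rule 1 yields at least $d$.

Suppose that $i+d\le e$.
Rule 1 does not apply, since it would imply $\min(\Lambda,\LPF[i])>e-i$.
If $i\ge q+p$, Rule 3 yields at least $d$.
So let $i<q+p$.
If $q>i$, the mismatch $T[q-1]\ne T[q-1+p]$ lies inside the fragment, and $q'-j=q-i$.
If $q\le i$, the whole fragment has period $p$, so $q'\le j$.
Moreover, $j<q'+p$, since otherwise the fragment would occur at $j-p$.
In both cases $a(j)$ is defined and $a(j)-j=a(i)-i$, so Rule 2 yields at least $d$.
\end{proof}

The queries are answered in batches by the following lemma, which is proved in Appendix~\ref{app:sweep}.

\begin{lemma}\label{lem:sweep}
Given an index, the following can be done in $O(m)$ words, with a maximizing anchor for each answer.
\begin{enumerate}
\item For an interval $J$, report $Q(a,t)$ for all anchors $a\in J$ and all $t\le\rho(a)$ in time
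\[
 O\Bigl(m\min(L,\log 2m)+\sum_{a\in J}(\rho(a)+1)\Bigr).
\]
The answers for each anchor appear in increasing order of $t$.
\item Answer any $O(m)$ queries in $O(m\log^2 2m)$ time.
\end{enumerate}
\end{lemma}

\section{Optimal Time and Space Construction of Approximate Parses}\label{sec:approx}
\begin{theorem}\label{thm:approx}
For a read-only string of length $N$ over $[1,N^{O(1)}]$, a parse with $O(z)$ phrases can be computed deterministically in $O(N)$ time and $O(z)$ words.
\end{theorem}

We alternate between extending a parse of a prefix and shrinking it.
Shrinking costs a polylogarithm of $\tau$ per phrase, and extending produces few enough phrases to pay for this.
Both operations match sampled positions with earlier ones, as in Ellert's approximation~\cite{Ellert23}.
Note that in a trie whose leaves are labeled by positions, subtree minima give every leaf its best match among the smaller positions in linear total time.

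\subsection{Shrink a Parse}
\begin{lemma}\label{lem:shrink}
In the setting of Section~\ref{sec:framework} with $N\le m\tau$, a fast computation produces a parse with at most $2z+2m$ phrases.
\end{lemma}
\begin{proof}
We define \emph{candidate} intervals.
Every literal of the given parse is a candidate.
For each $L=1,2,4,\ldots,\tau$, the local index supplies $O(m)$ further candidates, each with a known source.
\begin{itemize}
\item For each anchor $a$, we take $[a-\ell,a)$ and $[a,a+r)$. Here $\ell$ is the length of the best match of its left string with that of a smaller anchor, and $r$ is defined likewise for right strings.
\item For each group with $e(i)$ defined and $a(i)$ undefined, we take $[i,e(i))$ for its first position $i$.
\end{itemize}

For the analysis, cut each LZ77 phrase of length at least $2\tau$ into pieces with lengths in $[\tau,2\tau)$, and regard the other phrases as single pieces.
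There are at most $z+m$ pieces.
We claim that two candidates cover each piece.

The first occurrence of a character is a literal in every parse.
Let any other piece start at $i$ and have its length in $[L,2L)$.
Either $L=\tau$, or the piece is a whole phrase and $\LPF[i]<2L$.
In both cases $i$ is near, and by Lemma~\ref{lem:estimate} its estimate is at least the length of the piece.
If the estimate is a value $Q(a,t)$, the two candidates of $a$ cover the piece.
If it comes from Rule 3, then $y$ is visible, and the candidate of the group covers the piece.

It remains to find a minimum cover of $[0,N)$ by candidates.
The greedy algorithm does this in one scan in order of left ends.
We generate that order in $O(\log\tau)$ rounds.
Each round rebuilds the local indexes one by one and retains the next $m$ candidates, breaking ties in a fixed way.
Trimming the overlaps turns the cover into a parse.
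\end{proof}

\subsection{Extend a Parse}
\begin{lemma}\label{lem:extend}
Let $b$ be sufficiently large and $4\le\lambda\le b^{O(1)}$.
Suppose that the characters of $T$ are at most $b^{O(1)}$ and can be read in $O(1)$ time.
Given a parse of $T[0..x)$ with $O(b)$ phrases, we can output, from left to right, phrases extending it to $x'=\min(N,x+b\lambda)$ such that
\begin{enumerate}
\item $O(b)$ of them are copies, and
\item every literal is within distance $2\lambda$ of an end of an LZ77 phrase of $T$.
\end{enumerate}
This takes $O(b\lambda)$ time and $O(b\log b+\log N)$ extra bits.
\end{lemma}
\begin{proof}
Let $\#$ be a new character, and regard $T$ as padded with $\#$ on both sides.
We define a string $U$ without storing it.
For each $\gamma\in\Gamma$, it contains $T[\gamma-6\lambda..\gamma+6\lambda)\,\#$, with the characters at positions $\ge x$ replaced by $\#$.
Its last part is $T[x-6\lambda..x'+6\lambda)$.
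We pad $U$ at the front so that $|U|=\Theta(b\lambda)$.
Any character of $U$ can be read in $O(1)$ time.

By Theorem~\ref{thm:ks}, we compute the set $P$ for $U$ and $\lambda$, and the trie of the suffixes starting in $P$.
Since $|U|=b^{O(1)}$, this takes $O(b\lambda)$ time and $O(b)$ words of $\Theta(\log b)$ bits.
We pack these short words into machine words, with constant overhead per access.

We form two kinds of intervals in $U$, each having an earlier occurrence.
For $a\in P$, we take the longest match $[a,a+r)$ with a smaller position of $P$.
For consecutive $a<a^+$ in $P\cup\{0,|U|-1\}$ with $a^+-a>\lambda$, we take $[a+p,a^+)$, where $p\le\lambda/4$ is the shortest period of $U[a..a^+]$.
Such a period is found in linear time and constant space~\cite{FGGK15}.

Clip the intervals to the part of $U$ representing $T[x..x')$.
A clipped interval contains no $\#$, so its earlier occurrence in $U$ gives a source in $T$.
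We scan the intervals from left to right and output the new part of each as a copy.
Uncovered positions become literals.

Let $y\in[x,x')$ be farther than $2\lambda$ from all ends of LZ77 phrases.
Then $W=T[y-2\lambda..y+2\lambda]$ occurs earlier in $T$.
Its leftmost occurrence either lies in the last part of $U$, or lies in $T[0..x)$ and touches $\Gamma$.
In both cases $W$ occurs earlier in $U$.
Identify $y$ with its position in the last part, and let $a\le y$ be the last element of $P\cup\{0\}$.
If $y-a\ge\lambda$, an interval of the second kind covers $y$.
Otherwise $U[a-\lambda..a+\lambda]$ lies inside $W$, so the corresponding position of the earlier occurrence belongs to $P$.
Then the first interval of $a$ covers $y$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:approx}}
We keep a budget $s$ and a parse of a prefix with at most $10s$ phrases.

\textbf{Step 1: Reduce the alphabet.}
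We scan $T$ and store its distinct characters in a static dictionary, which is rebuilt at each new character.
For $k$ keys, the dictionary of~\cite{FKS84} has $O(1)$ lookup time and can be built deterministically in $O(k)$ words and $(k\log N)^{O(1)}$ time.
We stop early if $k$ exceeds $N^\varepsilon$.
For a small constant $\varepsilon>0$, this takes $O(N)$ time.

The initial budget is the number of characters found, so $s\le z$.
If the scan finished, the dictionary renames the characters to $[1,s]$.
Otherwise they are already at most $s^{O(1)}$.

\textbf{Step 2: Extend and shrink.}
Let $\tau(s)$ be the least power of two that is at least $\max(2,N/s)$.
Choose a constant $c$ such that Lemma~\ref{lem:shrink} takes $O(m\log^c\tau)$ time, and set
\[
 \lambda(s)=4\lceil\log^c\tau(s)\rceil,\qquad b(s)=\max\bigl(s,\lceil\sqrt{\log N}\rceil\bigr).
\]
We repeatedly call Lemma~\ref{lem:extend} with the current $b(s)$ and $\lambda(s)$ and a private copy of the current $\Gamma$.
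The phrases it outputs are appended to the parse one at a time.
Whenever the parse reaches $10s$ phrases, we apply Lemma~\ref{lem:shrink} to it with $m=s$ and $\tau=\tau(s)$, and keep the smaller of the two parses.
If more than $5s$ phrases remain, we double $s$.

\textbf{Space.}
Doubling implies $2z+2s>5s$, so $s\le2z$ throughout.
Also, $b(s)\log b(s)=O(s\log N)$.
Hence we use $O(z)$ words, and the final parse has $O(z)$ phrases.

\textbf{Time.}
Each shrinking follows at least $5s$ newly appended phrases, so it costs $O(\lambda(s))$ per phrase.
The value $\lambda(s)$ never increases.
Thus a call to Lemma~\ref{lem:extend}, together with the charges for its copies, costs $O(b\lambda)$.
Every call except the last advances by $b\lambda$ positions, and $b\lambda=O(N)$.
These costs sum to $O(N)$.

To count literals, fix a value of $s$.
The calls that begin and end with this budget stay inside a prefix whose LZ77 factorization has at most $10s$ phrases.
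They therefore output $O(s\lambda(s))$ literals in total.
At most one other call begins with this budget, and it outputs at most $b(s)\lambda(s)$ literals.
The charge for all these literals is
\[
 O\bigl(b(s)\lambda(s)^2\bigr)=O\bigl(\sqrt{sN}+\log^{O(1)}N\bigr).
\]
The budgets grow geometrically and are at most $2N$, so the sum is $O(N)$. \qed

\section{Optimal Time and Space Construction of the LZ77 Factorization}\label{sec:exact}
\begin{theorem}\label{thm:main}
For a read-only string of length $N$ over $[1,N^{O(1)}]$, the LZ77 factorization, including a source for each copy, can be computed deterministically in $O(N)$ time and $O(z)$ words.
\end{theorem}

We start from the parse of Theorem~\ref{thm:approx}, which has $m=\Theta(z)$ phrases.
Section~\ref{sec:few} finishes in $O(m\log^{c'}N)$ time for a constant $c'$, which suffices if $m\le N/\log^{c'}N$.
Section~\ref{sec:many} handles the remaining case.

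\subsection{Few Phrases}\label{sec:few}
A position $i\ge1$ is a \emph{jump} if $f(i)>f(i-1)$.
The values at the jumps determine $f$.
The following bound is modeled on the analysis of irreducible LCP values~\cite{KK20}.

\begin{lemma}\label{lem:jumps}
There are $O(z\log^3N)$ jumps, and their $\LPF$ values sum to $O(N\log^2N)$.
\end{lemma}
\begin{proof}
For a jump $i$ with $d=\LPF[i]\ge1$, let $j$ be the leftmost occurrence of $T[i..i+d)$.
Fix a set $K$ of positions, and consider the jumps for which both $[i,i+d)$ and $[j,j+d)$ lie in $K$.
We show that their values $d$ sum to $O(|K|\log^2N)$.

Take the trie of the reversed prefixes $T[0..a)$ and the trie of the suffixes $T[a..N)$, for $a\in K$.
At each node, call the edge to one child with the most leaves \emph{heavy} and the others \emph{light}.
Every leaf has $O(\log N)$ light edges above it.

For each $t\in[0,d)$, let $a=i+t$ and $a'=j+t$, and let $u$ and $v$ be their lowest common ancestors in the two tries.
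Then $u$ has depth $t$ because $i$ is a jump, and $v$ has depth $d-t$ because $d=\LPF[i]$.
We charge the pair $(i,t)$ as follows.
\begin{itemize}
\item If the edge from $u$ toward $a$ is light, we charge $(a,u)$. This determines $t$ and $i$.
\item Otherwise, if the edge from $v$ toward $a$ is light, we charge $(a,v)$. This determines $f(i)$, and hence the jump $i$ and $t$.
\item Otherwise both edges toward $a'$ are light, and we charge $(a',u,v)$. This determines $t$ and $d$. If jumps $i_1<i_2$ made the same charge, then $i_1+t$ and $i_2+t$ would both lie below $u$ and below the heavy child of $v$. This would give $\LPF[i_2]>d$, a contradiction.
\end{itemize}
There are $O(|K|\log^2N)$ possible charges, as required.

Taking all positions as $K$ bounds the sum.
Next, let $K$ consist of the $O(zL)$ positions within distance $2L$ of the set $\Gamma$ of the LZ77 factorization.
Every jump with $d\in[L,2L)$ qualifies, since $T[j..j+d)$ and $T[i-1..i+d)$ are both leftmost occurrences.
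So there are $O(z\log^2N)$ such jumps.
We sum over $L$ and add at most $z$ jumps with $d=0$.
\end{proof}

An \emph{$s$-batch} asks for $\LPF[i]$, and a source if it is positive, at $O(s)$ positions $i$ whose $\LPF$ values sum to $O(N\log^2N)$.

\begin{lemma}\label{lem:batches}
For any $s\ge1$, the factorization can be output from left to right with $O((1+z/s)\log^4N)$ $s$-batches, $O(s)$ further time per batch, and $O(s)$ words.
\end{lemma}
\begin{proof}
Let the next phrase start at $i_0$.
An interval $(u,v]$ contains a jump exactly when $f(u)<f(v)$.
Starting from $(i_0,N-1]$, we repeatedly halve all current intervals and retain the leftmost $s$ that contain a jump.
After $O(\log N)$ batches, we have the next $s$ jumps, or all remaining ones.
We then know $f$ from $i_0$ up to the $s$-th jump, or up to the end of $T$, and we follow the greedy parse until it leaves this range.
By Lemma~\ref{lem:jumps}, this is repeated $O(1+z\log^3N/s)$ times.
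One further batch for every $s$ phrases supplies the sources.

In a halving batch, only $O(1)$ queried positions lie between two consecutive jumps.
The $\LPF$ value of each is at most that of the preceding jump, so Lemma~\ref{lem:jumps} bounds their sum.
In a batch for sources, the sum is at most $N$.
\end{proof}

We apply Lemma~\ref{lem:batches} with $s=m$.
To answer a batch, let $\tau$ be the least power of two that is at least $N$.
For each $L\le\tau$, we build the local index and compute the estimates for the queried near positions by Lemma~\ref{lem:sweep}(2).
By Lemma~\ref{lem:estimate}, the largest estimate for $i$ is $\LPF[i]$, and the scale with $L\le\LPF[i]<2L$ provides a source.
The total is $O(m\log^{c'}N)$ time for a constant $c'$, and $O(m)$ words.

\subsection{Many Phrases}\label{sec:many}
Now let $m>N/\log^{c'}N$, and let $\tau$ be the least power of two that is at least $\max(2,N/m)$.
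Then $m\tau=O(N)$ and $\tau\le\log^{O(1)}N$.
In particular, a fast computation takes $O(m\log m)$ time.

\textbf{Step 1: Build the full index.}
Its anchors and groups are those of the local index for $L=\tau$.
We apply Theorem~\ref{thm:ks}(1) with $b=\Theta(m)$ to $T$ and to its reversal, which takes $O(N)$ time.
The left strings must then be cut to their lengths $\rho(a)$.
During a depth-first traversal, the cut point for $a$ is found among the first $\rho(a)+2$ nodes of the current path.
We radix sort the cut points, attach the leaves there, and prune the rest.
This takes $O(m\tau)$ time.

The full index stays in memory and serves the scale $\tau$.
Each scale $L<\tau$ uses its local index, which is rebuilt when needed and then discarded.
Every rebuilding gives the same index.

\textbf{Step 2: Set up buffers.}
For each scale $L$, let
\[
 B_L=\bigl\lceil m\log m\,\sqrt{L/\tau}\,\bigr\rceil .
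\]
We have $B_L\ge2L$ for large $N$.
The \emph{buffer} of the scale covers a set $I$ of $B_L$ consecutive near positions, or fewer at the end of $T$.
Let $i_0$ and $i_1$ be the first and last of them.
The buffer stores
\[
 g(i)=\min\bigl(\Lambda,\max(L,\LPF[i])\bigr)\qquad(i\in I),
\]
where $\Lambda=2L$ for $L<\tau$, and $\Lambda=i_1+2\tau-i$ for $L=\tau$.
By Lemma~\ref{lem:estimate}, replacing $\LPF[i]$ by its estimate does not change $g(i)$.

From one position of $I$ to the next, $g$ decreases by at most $1$.
This is clear for adjacent positions.
If a near position $i$ follows a position that is not near, then $L<\tau$ and $T[i..i+2L)$ lies inside a copy, so $g(i)$ has its maximum value $2L$.

Hence, if $g_r$ is the value at the $r$-th position of $I$, the numbers $2r+g_r$ strictly increase and are $O(|I|+L)$.
We store them as the set bits of a bit array, as in~\cite{Sad02}.
The values can be written in any order in $O(1)$ time each, and they are read by a left-to-right scan.
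All buffers together occupy $O(\sum_LB_L)=O(m\log m)$ bits, which is $O(m)$ words.

To \emph{refill} a buffer from a near position $i_0$, we build the index if $L<\tau$, determine $I$, and set $J=[i_0,i_1+2L]$.
All queries needed for the estimates on $I$ concern anchors in $J$.
We run Lemma~\ref{lem:sweep}(1) twice.
The first run writes the values given by Rule 1 and flags their positions in a temporary array of $|I|$ bits.
The second run applies Rule 2 to the unflagged positions, and a final scan fills in the rest.

For an answer $Q(a,t)$, we must know whether the position $a-t$ uses it, and the rank of that position in $I$.
For this, each anchor keeps a cursor in the sorted list of the groups that use it in the current rule, and each group stores the rank of its first position.
Since $t$ increases, the cursors move $O(m)$ times in total.
A refill therefore costs one fast computation plus
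\begin{equation}\label{eq:refill}
 O\Bigl(m\min(L,\log m)+|I|+\sum_{a\in J}(\rho(a)+1)\Bigr).
\end{equation}

\textbf{Step 3: Compute the phrase lengths.}
Let the next phrase start at $i$.
We visit $L=1,2,\ldots,\tau$ in order, skipping the scales at which $i$ is not near.
If $i$ is beyond the buffer of the scale, we refill it from $i$.
We then advance the scan of the buffer to $g(i)$.
At the first scale with $g(i)<\Lambda$, the length of the phrase is $g(i)$.

If there is no such scale, then $\LPF[i]\ge i_1+2\tau-i$ for the buffer of scale $\tau$.
We compute $\LPF[i]$ from the full index with $\Lambda=\infty$, answering its two queries by trying all anchors in $O(m)$ time.
The next phrase starts beyond $i_1$, so this happens at most once per refill.

\textbf{Step 4: Compute the sources.}
For each scale, we run Lemma~\ref{lem:sweep}(1) once with $J=[0,N]$.
Using cursors as above, we retain only the answers needed for phrases whose length is in $[L,2L)$.
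For $L=\tau$, we do so for all phrases of length at least $\tau$, with $\Lambda=\infty$.
Lemma~\ref{lem:estimate} gives the sources, and a phrase of length $1$ with estimate $0$ is a literal.

\textbf{Time.}
Fix a scale $L$.
The sets $I$ of its refills are disjoint.
Since $B_L\ge2L$, each anchor lies in at most two of the intervals $J$.
So the last two terms of~\eqref{eq:refill} sum to $O(mL)$ over all refills.
The same bound covers reading the buffers and testing nearness with a pointer into $\Gamma$.

The first refill and Step 4 cost $O(mL+m\log^{O(1)}\tau)$.
There are $O(mL/B_L)=O(\sqrt{L\tau}/\log m)$ further refills, and the remaining cost of each is $O(m\log m)$.
The total time is thus
\[
 \sum_{L=1,2,4,\ldots,\tau}O\bigl(mL+m\log^{O(1)}\tau+m\sqrt{L\tau}\bigr)=O(m\tau)=O(N).
\]
We store only the parse, the full index, one local index, the buffers, and the output, which take $O(m)$ words.
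This completes the proof of Theorem~\ref{thm:main}. \qed

\medskip
\textbf{Remark:}
For a general ordered alphabet with $\sigma\le z$ distinct characters, a balanced search tree converts each accessed character to an integer.
This gives $O(N\log 2\sigma)$ time and $O(z)$ words, which matches the comparison lower bound of~\cite{Kos15}.

\section{Time--Space Trade-off}\label{sec:tradeoff}
In this section, the phrases are written from left to right to a write-only output.

\begin{theorem}\label{thm:tradeoff}
\begin{enumerate}
\item For $1\le s\le N$, a Monte Carlo algorithm computes the factorization in $O(s)$ words and $N(1+z/s)\log^{O(1)}N$ time, with high probability.
\item Let $1\le k\le N/20$. An algorithm that uses $S\ge\log N$ bits and succeeds with probability at least $2/3$ needs $\Omega(N+Nk/S)$ worst-case time on strings with $z=\Theta(k)$.
\end{enumerate}
\end{theorem}
\begin{proof}
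Fischer et al.~\cite{FGGK15} find, with high probability, the leftmost occurrences of $s$ read-only patterns of total length $\ell$ in $O(N\log N+\ell)$ time and $O(s)$ words.
We answer an $s$-batch by simultaneous doubling and binary searches on the lengths, using $O(\log N)$ such calls.
The pattern for position $i$ has length at most $2\LPF[i]+1$, so $\ell=O(N\log^2N)$.
The first part now follows from Lemma~\ref{lem:batches}.

For the second part we use the method of Borodin and Cook~\cite{BC82}.
Let $T=X\,\$\,1\,2\cdots k$.
The string $X$ consists of $\#$, except that the characters $1,\ldots,k$ occupy uniformly random distinct \emph{slots} among its first $M=\lfloor|X|/2\rfloor$ even positions.
Then $2k\le z\le4k+3$.
The last $k$ phrases are single characters, and their sources are the slots of $1,\ldots,k$.
By averaging, we may fix the random choices, allowing them to depend on the time step, so that the algorithm succeeds on at least $2/3$ of these inputs.

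Reporting the slot of $1$ already needs $\Omega(N)$ time, so assume $k\ge4S$.
Suppose that the time is at most $N^2$, as there is nothing to prove otherwise.
Divide the computation into stages of $\lfloor M/8\rfloor$ steps.
The start of a stage is described by its number, the memory, and the count of the last $k$ phrases already written.
There are $O(N^22^S)=O(2^{3S})$ such descriptions.

Fix a description and let $r=2S$.
If the stage correctly writes the next $r$ slots, then after also probing those slots it has found $r$ specified characters with at most $M/8+r\le M/4$ probes.
The contents of distinct slots, listed in the order in which they are probed, are uniformly distributed even for adaptive probes.
So this event has probability at most $4^{-r}=2^{-4S}$.

By the union bound, there is an input on which the algorithm succeeds and every stage writes fewer than $2S$ of the last $k$ phrases.
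On this input there are more than $k/(2S)\ge2$ stages, so the time is $\Omega(Nk/S)$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Trace Fragments: Proof of Lemma~\ref{lem:trace}}\label{app:trace}
Let $d$ be the common length.
We put a token at the start of each fragment and process the phrases from right to left.
Tokens at the same position are fused, with a linked list of their fragments.

A token in a literal is reported and removed.
For a copy $[u,v)$ with source $u-\delta$, we first report and remove its tokens at positions greater than $v-d$.
Then, for $k=\log\tau,\ldots,1,0$, we move the tokens in
\[
 [\,u+(2^k-1)\delta,\ u+(2^{k+1}-1)\delta\,)
\]
to the left by $2^k\delta$.
Since $T[u-\delta..v)$ has period $\delta$, every token still marks an occurrence of its fragment.
Afterward no token remains in $[u,v)$.
There are $O(m\log\tau)$ moves in total.

For each aligned interval of length $\tau$, we keep its tokens in a balanced search tree with relative offsets.
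A tree has at most $\tau$ keys, so searching, splitting, shifting, and joining take $O(\log\tau)$ time.
A move consists of $O(1)$ splits, one shift, and at most two merges of possibly interleaved sets.
A merge repeatedly splits off a maximal initial segment of one set and appends it to the result.
If there are $k$ alternating segments, this takes $O(k\log\tau)$ time.

Define the potential as the sum of the binary logarithms of the distances between consecutive keys in each tree.
It is nonnegative, and initially it is $O(m\log\tau)$.
Splits and shifts do not increase it.
We account for a fusion as a deletion before the merge.
There are $O(m)$ fusions, each costing $O(\log\tau)$ in time and potential.

Consider a merge with gaps $g_1,\ldots,g_{k-1}$ between its $k\ge2$ segments.
Before the merge, the gap between segments $i$ and $i+2$ was at least $g_i+g_{i+1}\ge2\sqrt{g_ig_{i+1}}$.
So the potential drops by at least $k-2-\log\tau$.
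Hence the values $k$ sum to $O(m\log^2\tau)$, and the total time is $O(m\log^3\tau)$. \qed

\subsection{Answer Queries in Batches: Proof of Lemma~\ref{lem:sweep}}\label{app:sweep}
We decompose the trie of left strings into heavy paths, always following a child with the most leaves, and process the paths from the top down.
A path receives the anchors below its top node, listed in the leaf order of the trie of right strings.

Let $t_0$ be one more than the depth of the parent of the top node, or $0$ for the root.
For a listed anchor $a$, let $\xi(a)$ be the common prefix length of its left string and the left string at the end of the path.
The path handles the queries $(a,t)$ with $t_0\le t\le\xi(a)$.
For such a query, the anchors whose left strings share $t$ characters with that of $a$ are exactly the listed anchors $a'$ with $\xi(a')\ge t$.
Queries with larger $t$ belong to a subtree hanging off the path.

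One traversal of the subtree computes the values $\xi$ in sorted order.
One scan of the list then distributes it, preserving the order, among the subtrees hanging off the path.
Both take time linear in the length of the list.
An anchor $a$ occurs in $O(\min(\rho(a)+1,\log2m))$ lists, so the total is $O(m\min(L,\log2m))$.
The lists waiting to be processed are disjoint, so they take $O(m)$ words.

On a path, we increase $t$ and delete each anchor $a$ from the list when $t$ exceeds $\xi(a)$.
Because the list is in leaf order, a maximizing anchor for $Q(a,t)$ is the closest list element smaller than $a$ on one of its two sides.

For the first part, we leave out the anchors to the right of $J$ and also keep the anchors in $J$ in a second linked list.
We go through $t=t_0,t_0+1,\ldots$ as long as this second list is nonempty.
All listed anchors outside $J$ are smaller than all anchors in $J$.
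So it suffices to look at each maximal sequence of consecutive list elements from $J$, together with its two neighbors.
A stack scan of the sequence in each direction finds all closest smaller elements.
This takes $O(1)$ time per reported answer.

For the second part, we sort the queries by $t$ and distribute them together with their anchors.
On each path we keep the list in a balanced tree with subtree minima and visit only the queried values of $t$.
Each deletion and each query takes $O(\log2m)$ time, for a total of $O(m\log^22m)$. \qed

\end{document}
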